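\documentclass{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\lk}{\operatorname{lk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\step}[1]{\smallskip\noindent{\it #1}\ }

\title{Eulerian complexes that violate the Upper Bound Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove Klee's conjecture that the Upper Bound Theorem extends to all
Eulerian simplicial complexes. For each large constant $\lambda$ and all
large $m$, we construct a $2m$-dimensional Eulerian complex on
$\lfloor\lambda m\rfloor$ vertices with more facets than the cyclic
$(2m+1)$-polytope on the same number of vertices.
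\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to decide whether the Upper Bound Theorem
holds for Eulerian complexes with arbitrary singularities. It does not.

We first fix the terminology. A finite simplicial complex $\Delta$ is
{\em pure} if its maximal faces, the {\em facets}, all have the same size.
A pure complex is {\em Eulerian} if
$$
\chi(\lk G)=1+(-1)^{\dim(\lk G)}
$$
for all faces $G$, the empty face included. We write $f_i(\Delta)$ for the
number of $i$-dimensional faces and $C_d(n)$ for the cyclic $d$-polytope
with $n$ vertices. A $(d-1)$-dimensional complex on $n$ vertices satisfies
the Upper Bound Conjecture (UBC) if $f_i(\Delta)\leq f_i(C_d(n))$ for all
$i<d$.

Motzkin \cite{Motzkin} proposed the UBC for polytopes, and McMullen
\cite{McMullen} proved it. In 1964 Klee \cite{Klee1} established it for
Eulerian complexes whose number of vertices exceeds a quadratic function of
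$d$, and conjectured it for all Eulerian complexes. Later work confirmed
his conjecture under restrictions on the singularities. Stanley
\cite{Stanley} treated spheres, and Novik \cite{Novik} treated Eulerian
homology manifolds. The main theorem of Hersh and Novik \cite{HN} covers
odd-dimensional Eulerian complexes with isolated singularities. Novik and
Swartz \cite{NS} handled Eulerian pseudomanifolds with homologically
isolated singularities when $n\geq 3d-4$. See \cite[Section 4.2]{KN} for a
survey, in which the general case is listed as open. Our result settles it.

\begin{theorem} \label{main}
There is a constant $\lambda_0$ with the following property. For every
$\lambda\geq\lambda_0$ there is an $\epsilon>0$ such that, for all
sufficiently large $m$, some $2m$-dimensional Eulerian complex $\Delta$ on
$n=\lfloor\lambda m\rfloor$ vertices satisfies
$$
f_{2m}(\Delta)\geq(1+\epsilon)\,f_{2m}(C_{2m+1}(n)).
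$$
\end{theorem}

Thus Klee's conjecture fails in every large even dimension, and the
quadratic hypothesis in his theorem cannot be replaced by any linear one.

The starting point is Klee's own. By the Dehn--Sommerville relations
\cite{Klee}, $f_{2m}$ is an alternating combination of the numbers of
faces with at most $m$ vertices, so omitting sets of size $m-1$ can
increase it. We fix a large set $F$ and arrange, roughly speaking, that
its typical supersets are faces up to size $m-2$ and no further. This
destroys the Euler condition along the boundary of $F$. We restore it by
adding and removing only faces with more than $m$ vertices.

Section~\ref{towers} sets up the notation and the basic complexes.
Section~\ref{repair} constructs the device that changes the Euler
characteristic of a single link. Theorem~\ref{main} is proved in
Section~\ref{proof}, and Section~\ref{remarks} contains some remarks.

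\section{Face polynomials and towers} \label{towers}

We identify a finite family $\mathcal A$ of sets with the polynomial
$\sum_{G\in\mathcal A}y^G$, where $y^G=\prod_{v\in G}y_v$. The product of
families on disjoint ground sets is then the family of unions. For a
polynomial $\Phi$, let $\Phi^*$ be the result of substituting $-1-y_v$ for
each $y_v$. Call $\Phi$ {\em even} if $\Phi^*=\Phi$ and {\em odd} if
$\Phi^*=-\Phi$, and put $\tr\Phi=\Phi+\Phi^*$. If $\Psi$ is even, then
$\tr(\Phi\Psi)=(\tr\Phi)\Psi$. The coefficient of $y^G$ in $\mathcal A^*$
is $\sum_{G\subseteq H\in\mathcal A}(-1)^{|H|}$. Hence a pure
$(d-1)$-dimensional complex $\Delta$ is Eulerian if and only if
$\Delta^*=(-1)^d\Delta$.

Let $\Phi(y)$ be obtained by setting every $y_v$ equal to $y$. Put
$x=y(1+y)$, and regard $y=(\sqrt{1+4x}-1)/2$ as a power series in $x$. We
will use the standard Catalan expansion
\begin{equation} \label{catalan}
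\frac{y^p}{1+2y}=\sum_{i\geq0}(-1)^i\binom{p+2i}{i}x^{p+i}.
\end{equation}

\begin{lemma} \label{DS}
{\rm(i)} If $\Delta$ is Eulerian of dimension $2m$, then
$f_{2m}(\Delta)=2[x^m]\frac{\Delta(y)}{1+2y}$. The right side depends only
on the faces with at most $m$ vertices.

{\rm(ii)} If $\mathcal A$ is an even family whose members have sizes
between $j$ and $2j$, then $\mathcal A(y)=ax^j$, where $a$ is the number
of members of size $2j$.
\end{lemma}

\begin{proof}
An even polynomial in $y$ is a polynomial in $x$, and an odd one is $1+2y$
times a polynomial in $x$. Compare degrees and orders of vanishing.
\end{proof}

Let $C$ be a cycle graph, which we also identify with its vertex set. For
$2j<|C|$, let $N^j(C)$ consist of the vertex sets that can be covered by
$j$ edges of $C$. If $C$ has a marked edge and $2j+2\leq|C|$, let $M^j(C)$
be the complex whose facets consist of one end of the marked edge and $j$
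disjoint edges avoiding that end. By Gale's evenness condition
\cite{Gale}, these are the boundary complexes of $C_{2j}(|C|)$ and
$C_{2j+1}(|C|)$. Both contain all sets of at most $j$ vertices, and
$N^j(C)\subset M^j(C)$.

The {\em splice} $C\#C'$ of two disjoint cycles arises by deleting an edge
$uu'$ of $C$ (the marked one, if there is one) and an edge $vv'$ of $C'$,
and adding $uv$ and $u'v'$. The two new edges cover $u,u',v,v'$, so
\begin{equation} \label{splice}
N^i(C)N^j(C')\subseteq N^{i+j+1}(C\#C'),\qquad
M^i(C)N^j(C')\subseteq N^{i+j+1}(C\#C').
\end{equation}

\begin{definition}
A {\em tower} $X$ is a chain
$\{\emptyset\}=X^0\subset X^1\subset\dots\subset X^J$ of Eulerian
complexes with $\dim X^j=2j-1$. Its {\em strata} are the even families
$X[j]=X^j-X^{j-1}$, where $X^{-1}=0$. Members of $X[j]$ have {\em level}
$j$. A {\em cell} of level $j$ is an even subfamily of $X[j]$, no member of
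which contains or is contained in a member of $X[j]$ outside it. A tower
is {\em complete} if each $X^j$ contains all sets of at most $j$ vertices
and $X^J$ is the boundary of the simplex on the vertex set.
\end{definition}

Every member of a cell of level $j$ lies in a member of size $2j$. The
{\em product} of towers on disjoint vertex sets is the tower in which
levels add; products of cells are cells of the product. The complexes
$N^j(V)$ of a cycle $V$ form a tower $N(V)$, which is complete if $|V|$ is
odd. We write $V[j]$ for its strata.

The next lemma places short cycles inside a complete tower.

\begin{lemma} \label{envelope}
Let $b,p\geq1$, and let $V_1,\ldots,V_e$ be disjoint cycles with
$|V_i|=2\kappa_i+1$ and $1\leq\kappa_i\leq b+1$. There are further cycles
$V_1^+,\ldots,V_e^+$ and a complete tower $X$ on the $r$ vertices of all
these cycles, where $2p\leq r\leq2p+O(e(b+e))$, with the following
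property. Up to level $b+1$, $X$ is a product $A_1\cdots A_e$, where $A_i$
is a tower on $V_i\cup V_i^+$ that agrees with $N(V_i)N(V_i^+)$ up to
level $\kappa_i$.
\end{lemma}

\begin{proof}
Put $J=b+1+2e$. Take each $V_i^+$ longer than $2J$, with $r$ odd and in
the stated range. For $\kappa_i<j\leq J$ let $A_i^j=N^j(V_i\#V_i^+)$. By
(\ref{splice}), $A_i$ is a tower.

Starting from $A_1\cdots A_e$, make $2e-1$ changes: replace the $A_i$ by
$N(V_i\#V_i^+)$ one at a time, and then splice the resulting cycles, one
splice at a time, into a single cycle $C$. In each of these towers the
$j$-th member, $j\leq J$, contains all sets of at most $j$ vertices. By
(\ref{splice}), the $j$-th member before a change lies in the $(j+1)$-st
member after it. So we may take for $X^j$ the $j$-th member of
$A_1\cdots A_e$ if $j\leq b+1$, the $j$-th member after $j-b-1$ changes if
$b+1<j\leq b+2e$, and $N^j(C)$ for larger $j\leq(r-1)/2$.
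\end{proof}

Split each stratum of $A_i$ of level at most $\kappa_i$ into the cells
$V_i[a]V_i^+[a']$, and leave its other strata whole. The products of these
pieces that have level at most $b+1$ are cells of $X$. We call them
{\em atoms}.

\section{Repairing a single link} \label{repair}

From now on $\eta>0$ is small, $\xi=\eta(1+\eta)$, and $p=2g+1$ is an odd
integer with $|p-2/\xi|\leq1$. Thus $p\xi\to2$ as $\eta\to0$. The
{\em weight} of a family is $\wt\mathcal A=\mathcal A(\eta)$. By
Lemma~\ref{DS}(ii), a cycle $V$ satisfies $\wt V[a]\leq(|V|\xi)^a/a!$.

\begin{proposition} \label{gadget}
For $1\leq b<2p$ there is a complete tower $\tX$ on $r_b$ vertices,
$2p\leq r_b\leq2p+O(b^4)$, with a partition of its strata into cells. One
cell of level $b$ and one of level $b+1$ are called {\em special}, and
there are families $E$ and $P$ such that:
\begin{itemize}
\item[(a)] $E$ is even, lies in the special cell of level $b$, and is
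upward closed in $\tX^b$. Every face of $\tX^b$ outside $E$ lies in a
facet of $\tX^b$ outside $E$.
\item[(b)] $P$ lies in the special cell of level $b+1$, and $\tX^b\cup P$
is a simplicial complex. The maximal members of $P$ have size $2b+1$.
\item[(c)] $\tr P=1-E$.
\item[(d)] If $\tau_b$ is the total weight of the two special cells, then
$\sum_{b<2p}\tau_b\to0$ as $\eta\to0$.
\end{itemize}
\end{proposition}

Since $\tr y_u=-1$, part (c) gives, for a new vertex $u$,
\begin{equation} \label{unit}
\tr(P-y_uE)=1.
\end{equation}
So adding $P$ and removing $y_uE$ affects the Euler condition at the empty
face only. Part (d) will let us do this in many places without collisions.

We begin with an identity. Put $\varepsilon=10^{-5}$ and
$\ell=\lfloor\varepsilon b\rfloor$. Take disjoint cycles
$S_1,\ldots,S_{b+1}$ of length $2\ell+3$, and $B_{t,s},\bar B_{t,s}$
$(0\leq t\leq b,\ 1\leq s\leq b+1)$ of length $2b+3$. Call
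$B_{t,s}\cup\bar B_{t,s}$ a {\em pair}. Let $X$ be the tower that
Lemma~\ref{envelope} provides for all these cycles. Throughout this
section $\lev$ refers to $X$.

A {\em node} is an atom of level at most $b$ of the form
$$
\gamma=S_1[i_1]\cdots S_t[i_t]\,B_{t,1}[j_1]\cdots B_{t,s}[j_s],
$$
where $t,s\geq0$, all $i_a,j_a\geq1$, and all $i_a\leq\ell$. Its
{\em sign} is $(-1)^{t+s}$ and its {\em rest} is $\rho=b-\lev\gamma$. It
is {\em final} if its sign is negative and $\rho\leq\ell$. Discard every
node that arises from a final node by appending $B$-factors. Each
remaining node gives {\em segments} $(c,V,k)$ of the same sign, where
$k=b-\lev c$:
\begin{itemize}
\item a final node gives the one segment with $c=\gamma$ and $V=S_{t+1}$;
\item any other node gives the segments with $c=\gamma S_{t+1}[i]$,
$0\leq i\leq\min(\ell,\rho)$, and $V=B_{t,s+1}$.
\end{itemize}
The {\em fiber} of a segment consists of the sets $H_0\cup H_1$ with
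$H_0\in c$, where $H_1\subseteq S_{t+1}$ in the first case and
$H_1\subseteq B_{t,s+1}\cup\bar B_{t,s+1}$ in the second.

\begin{lemma} \label{segments}
{\rm(i)} Summing over all segments with their signs,
$\sum\pm c\,N^k(V)=1$.

{\rm(ii)} Distinct segments of the same sign have disjoint fibers.
\end{lemma}

\begin{proof}
Put $Q(\gamma)=\gamma N^{\min(\ell,\rho)}(S_{t+1})$. The terms $cN^k(V)$
of a node $\gamma$ add up to $Q(\gamma)$ if $\gamma$ is final, and to
$Q(\gamma)+\sum_{j=1}^{\rho}Q(\gamma B_{t,s+1}[j])$ otherwise. So the
signed sum telescopes to $\sum(-1)^tQ(\gamma)$ over the nodes with $s=0$.
For these, $Q(\gamma)=\gamma+\sum_{i=1}^{\min(\ell,\rho)}\gamma
S_{t+1}[i]$, and the sum telescopes again, to $1$.

For (ii), take a set in a fiber. If it meets a pair, that pair determines
$t$. The last pair it meets has second index $s$ or $s+1$, so the sign
determines $s$. If it meets no pair, then $s=0$. The last $S$-cycle it
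meets then has index $t$ or $t+1$, so the sign determines $t$. Its levels
on the individual cycles now determine the node and the segment.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gadget}]
Choose a vertex $w$ in each of our cycles $V$, and put
$$
I^k(V)=\{G\cup\{w\}:\ G\in N^k(V),\ G\cup\{w\}\notin N^k(V)\}.
$$
Write $N^k(V)=\Phi_0+y_w\Phi_1$ with $\Phi_0,\Phi_1$ free of $y_w$.
Evenness gives $\Phi_1^*=-\Phi_1$ and $\Phi_0^*=\Phi_0-\Phi_1$. Since
$I^k(V)=y_w(\Phi_0-\Phi_1)$, we obtain
\begin{equation} \label{trI}
\tr I^k(V)=-N^k(V).
\end{equation}

For a pair $B\cup\bar B$ with chosen vertices $w,\bar w$, let
$\Gamma=N(B)N(\bar B)$. Let $\Gamma',B',\bar B'$ be the images of
$\Gamma,B,\bar B$ under the transposition of $w$ and $\bar w$. Adding a
vertex raises a level by at most one. Hence
$\Gamma^j\subseteq\Gamma'^{j+1}$ and $\Gamma'^j\subseteq\Gamma^{j+1}$ for
$j\leq b$. For the same reason, a subset of $B$ in $\Gamma'^j$ lies in
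$\Gamma^j$, and a subset of $B'$ in $\Gamma^j$ lies in $\Gamma'^j$.

Every positive segment has the form $(c,B,k)$. With $\sum^+$ and $\sum^-$
running over the positive and the negative segments, define $\tX^j=X^j$ for
$j\neq b$, and
\begin{gather*}
\tX^b=X^b+{\sum}^+c\,(\Gamma'^k-\Gamma^k),\qquad
E={\sum}^+c\,B'[k],\\
P={\sum}^+c\,\bigl(y_wB'[k]-I^k(B)\bigr)+{\sum}^-c\,I^k(V).
\end{gather*}
Then $\tX^b$ and $E$ are even, and (c) follows from (\ref{trI}) and
Lemma~\ref{segments}(i). Note that
\begin{equation} \label{piece}
y_wB'[k]-I^k(B)=\{G\cup\{w\}:\ G\in B'[k],\ G\cup\{\bar w\}\in N^k(B')\}.
\end{equation}

\step{Step 1: $\tX^b$ is a complex.}
By Lemma~\ref{segments}(ii), $\tX^b$ arises from $X^b$ by deleting and
adding sets in disjoint fibers. A deleted set has level $b$, has more than
$b$ vertices, and meets the pair of its segment but no later pair. An
added set has level $b+1$ and meets $\bar B$. In particular
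$X^{b-1}\subseteq\tX^b\subseteq X^{b+1}$. We claim:
\begin{itemize}
\item[$(*)$] Let $(c,B,k)$ be positive, $H_0\in c$, and
$H_1\in\Gamma^{k+1}\cap\Gamma'^{k+1}$. If $G\subseteq H_0\cup H_1$ and
$G\cap H_0\notin c$, then $G\in\tX^b$.
\end{itemize}
Indeed, $G\cap H_0$ has smaller level than $c$, so $\lev G\leq b$. If $G$
were deleted, it would have level $b$ and would therefore meet
$B\cup\bar B$. The segment deleting it would have this same pair and some
$k_1\geq k+1$. But $G\cap H_1\in\Gamma'^{k_1}$, so $G$ is not deleted.

A subset of an added set lies in $c\,\Gamma'^k$ or is covered by $(*)$. A
subset of a retained set has level less than $b$ or lies in the same atom,
and is retained in either case. So $\tX^b$ is a complex.

\step{Step 2: the family $E$.}
Members of $E$ have level at least $b$. Let $G\in c\,B'[k]$ and
$G\subseteq H\in\tX^b$. We show that $H$ lies in the fiber of $(c,B,k)$,
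which forces $H\in c\,B'[k]$. This is clear if $\lev H=b$, since $G$ and
$H$ then share an atom. Otherwise $H$ was added by a segment
$(c_1,B_1,k_1)$. If the part of $G$ outside the pair of $B_1$ lies in
$c_1$, the two segments coincide. If not, the part of $G$ inside that pair
lies in $\Gamma'^{k_1}$ but not in $\Gamma^{k_1}$, so it meets $\bar B_1$.
Then $B_1=B$ and $k>k_1$, which is impossible because this part lies in
$B'[k]$. Thus $E$ is upward closed.

Now let $G\in\tX^b$ be outside $E$. If $G$ lies in a positive fiber, it
has some level $i<k$ on $B'$, and it extends to a facet in
$c\,B'[i]\bar B'[k-i]$. Otherwise extend $G$ within its atom. If
$\lev G<b$, also add a facet of $N^{b-\lev G}(B^+)$ for some $B$ such that
$G$ avoids $B\cup B^+$. In all cases we get a facet of size $2b$ outside
$E$. Members of $E$ also extend to size $2b$. So $\tX^b$ is pure, and
$\tX$ is a complete tower.

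\step{Step 3: the family $P$.}
Members of a negative term $c\,I^k(V)$ have level $b+1$ and avoid all
barred cycles. Members of a positive term have their part in the pair in
$\Gamma'[k+1]\cap\Gamma^{k+1}$, and by (\ref{piece}) those avoiding
$\bar B$ have level at most $b$. With Lemma~\ref{segments}(ii), this shows
that the terms of $P$ are disjoint families in $X^{b+1}-\tX^b$. From their
descriptions, every member extends within its term to size $2b+1$.

A subset of a member of a positive term is covered by $(*)$, or lies in
$c\,\Gamma'^k$, or lies in the same term by (\ref{piece}). A subset $G$ of
a member of a negative term lies in the same term if $\lev G=b+1$.
Otherwise $G\in X^b$, and $G$ avoids all barred cycles. If $G$ was deleted
by $(c,B,k)$, then $H=G\cap B$ lies in $N^k(B)$ but not in $\Gamma'^k$.
Hence $w\in H$ and $H\setminus\{w\}\in B'[k]$, so $G\in P$ by
(\ref{piece}). Thus $\tX^b\cup P$ is a complex.

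\step{Step 4: the cells.}
Call an atom of level $b$ or $b+1$ {\em basic} if it lies in a fiber. Call
it {\em near} if one of its members is comparable with a member of a basic
atom; basic atoms are near. The special cells consist of the members of
$\tX[b]$ and of $\tX[b+1]$ that lie in near atoms. They contain $E$ and
$P$ respectively. The remainder of each of these two strata is a union of
atoms of that level, hence even, and so the special part is even too.
Every set whose level was changed lies in a basic atom. Therefore no
special set is comparable with a non-special set of the same stratum, and
both parts are cells. Leave all other strata whole. This completes (a) and
(b).

\step{Step 5: the weights.}
A near atom is a product of strata of the cycles $V_i$ and $V_i^+$. Its
vector of levels differs by at most one unit from that of a basic atom. If
the latter belongs to a node with parameters $t,s$, then apart from at
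most one unit the vector is supported on
$$
S_1,\ldots,S_{t+1},\ B_{t,1},\ldots,B_{t,s+1},\ \bar B_{t,s+1}.
$$
These are at most $b+3$ cycles, and their levels sum to $b$ or $b+1$.
Hence
$$
\tau_b\leq(b+1)^2\,4^{b+2}\,(1+r_b\xi)\,\max\prod\frac{(|V|\xi)^{a_V}}{a_V!},
$$
where the maximum is over the vectors $(a_V)$ that occur on such lists.
For fixed $b$ this tends to $0$ with $\eta$.

For small $\eta$ we have $(2b+3)\xi\leq9$, $(2\ell+3)\xi\leq9\varepsilon$,
and $r_b\xi=O(b^4)$, uniformly in $b<2p$. If $i_1+\dots+i_t\geq b-\ell$,
the product is at most $9^{b+1}(9\varepsilon)^{b-\ell-1}$. Otherwise,
remove the last $\min(s,2)$ $B$-factors from the node. The result has rest
greater than $\ell$. This is clear for $s\leq2$. For $s\geq3$, one of the
two nodes obtained by removing one or two factors is negative, and neither
is final. So the levels on $B_{t,s-1}$, $B_{t,s}$, $B_{t,s+1}$,
$\bar B_{t,s+1}$ and $S_{t+1}$ sum to at least $\ell$, and the product is
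at most $9^{b+1}/\lceil\ell/5\rceil!$. As
$36(9\varepsilon)^{1-\varepsilon}<1$, the $\tau_b$ are bounded by a
summable sequence independent of $\eta$. Part (d) follows by dominated
convergence.
\end{proof}

\section{The proof of Theorem \ref{main}} \label{proof}

Put $\eta=1/(\lambda-2)$, define $\xi,p,g$ as above, and let $K=2p$ and
$\delta=1/100$. Fix absolute constants $h,t_0,T$ as follows. A Poisson
variable of mean $8$ is less than $h$ with probability greater than
$1-\delta$. The maximum of $T$ independent Poisson variables of mean $4$
equals $t_0$ with probability greater than $1-\delta$. The second choice
is possible because the ratio of consecutive Poisson tails tends to $0$.
We assume that $\lambda$ is large and that $m$ is large in terms of
$\lambda$.

\subsection*{The initial complex}
Take cycles $F,U_0,U_1$ of lengths $p$, $2h+3$, $4p$. Let $uu'$ be the
marked edge of $U_0$. Put $U=U_0\#U_1$, mark an edge in each of $U$ and
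$F\#U$, and let $J=(p+|U|)/2-1$. Define
$$
R^j=\begin{cases}\sum_{i\leq j}M^{j-i}(U_0)\,U_1[i],&j\leq h,\\
M^j(U),&h<j<K,\end{cases}
$$
$$
Y^j=\begin{cases}\sum_{i\leq\min(g,j)}F[i]\,R^{j-i},&j<K,\\
M^j(F\#U),&K\leq j\leq J.\end{cases}
$$
Here $F\#U$ is spliced at the marked edge of $U$. By (\ref{splice}), both
$R^j$ and $Y^j$ are increasing chains of $2j$-dimensional Eulerian
complexes. For $j<K$, the set $F$ is not in $Y^j$, while every set of at
most $j$ vertices not containing $F$ is. For $j\geq K$, all sets of at
most $j$ vertices are in $Y^j$. The $Y$-level of a set is the least $j$
for which it lies in $Y^j$.

Let $W$ be the product of the following towers on new vertices.
\begin{itemize}
\item The towers of $T$ cycles $D_1,\ldots,D_T$ of length $2p+1$.
\item For each $1\leq b<K$, a number $z_b$ of {\em blocks of type $b$}.
Such a block is the product of a copy of the tower $\tX$ of
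Proposition~\ref{gadget} and the tower of a {\em spare} cycle of length
$r_b$. If $1/\pi_b$ is the weight of all faces of a block, then
$z_b=\lceil p^2/\pi_b\rceil$.
\item The tower, up to level $m$, of a cycle $Z$ whose length brings the
total number of vertices to $n$.
\end{itemize}
The number $n_0=n-|Z|$ does not depend on $m$. The cells $\theta$ of $W$
that we use are the products of strata of the cycles and cells of the
copies of $\tX$. In $\theta$, a block is {\em empty} if it has level $0$.
It is {\em special} if its $\tX$-factor is a special cell and its spare
cycle has level $0$. Let
$$
\Delta_0=\sum_{\lev\theta\leq m}\theta\;Y^{\min(m-\lev\theta,\,J)}.
$$
This complex consists of the sets whose {\em total level}, the sum of the
$Y$-level and the $W$-level, is at most $m$. It is odd. It is pure of
dimension $2m$, since the level in $Z$ can always be raised.

\subsection*{The modification}
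Let $\mu(\theta)$ be the largest level of $\theta$ on the cycles $D_i$,
and let $\sigma(\theta)$ be its number of special blocks. Put
$q=g+3+t_0\leq p$, $\sigma_0=\lfloor p^2/4\rfloor$, and $a_+=\max(a,0)$.
Call $(\theta,\nu)$ {\em admissible} if $0\leq\nu<h$ and
$m-\lev\theta<K$, if $\theta$ has at least $p^2/2$ empty blocks of each
type, and if
\begin{equation} \label{adm}
m-\lev\theta-\nu\;\geq\;g+(q-\mu(\theta))_++(\sigma(\theta)-\sigma_0)_+ .
\end{equation}
Then $\sigma(\theta)+1\leq\sigma_0+K\leq p^2/2$. Let
$L=\sum\theta\,U_1[\nu]$, summed over the admissible pairs. We will add
$y^FL$ to $\Delta_0$. Since $p$ is odd, $\tr y^F=-\sum_{i\leq g}F[i]$, so
\begin{equation} \label{defect}
\tr(y^FL)=-\sum\omega,\qquad\omega=F[i]\,U_1[\nu]\,\theta,
\end{equation}
where $0\leq i\leq g$ and $(\theta,\nu)$ is admissible. Put
$b(\omega)=m-i-\nu-\lev\theta$, so that $0\leq b(\omega)<K$.

To each $\omega$ with $b(\omega)\geq1$ we assign an empty block of type
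$b(\omega)$. The {\em pattern} of a cell is the pair $(\Sigma,\Omega)$ of
its sets of special and of empty blocks. Consider the triples
$(\Sigma,\Omega,b)$ in which $|\Sigma|+1\leq p^2/2$ and $\Omega$ contains
at least $p^2/2$ blocks of type $b$. Join such a triple to the pattern
$(\Sigma\cup\{\beta\},\Omega\setminus\{\beta\})$ for each
$\beta\in\Omega$ of type $b$. Triples have degree at least $p^2/2$, and
patterns have degree at most $p^2/2$. By Hall's theorem, some matching
covers all triples. Let $\beta(\omega)$ be the block that it selects for
the pattern of $\theta$ and $b(\omega)$. Let $P_\omega,E_\omega$ be the
copies of $P,E$ in that block. Define
$$
\Delta=\Delta_0+y^FL+\sum_{b(\omega)\geq1}\omega\,(P_\omega-y_uE_\omega)
-\sum_{b(\omega)=0}y_{u'}\,\omega .
$$
By (\ref{unit}) and (\ref{defect}), $\tr\Delta=0$.

\begin{lemma} \label{complex}
$\Delta$ is a pure simplicial complex of dimension $2m$, and hence is
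Eulerian.
\end{lemma}

\begin{proof}
In a member of $\omega P_\omega$ or $y_u\omega E_\omega$, the block
$\beta(\omega)$ is special and all other blocks are as in $\theta$. Since
we used a matching, the resulting pattern determines $\beta(\omega)$, and
so the cells containing the set determine $\omega$. Members of
$\omega P_\omega$ have total level $m+1$. Members of $y^FL$ are not in
$\Delta_0$, because $F\notin Y^j$ for $j<K$. Members of
$y_u\omega E_\omega$ and $y_{u'}\omega$ have total level $m$. Thus $\Delta$
arises from $\Delta_0$ by adding distinct new sets, all avoiding $U_0$,
and removing distinct faces, each containing exactly one vertex of $U_0$.

\step{Closure.}
A face of $\Delta_0$ containing a removed face has the same level in every
factor, and so lies in the same cells. It has no further vertex in $U_0$,
since $M^0(U_0)$ consists of two points. By Proposition~\ref{gadget}(a),
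it is removed as well. It remains to consider subsets of added sets.

Take a subset of a member of $\omega P_\omega$. If its part outside
$\beta(\omega)$ drops in level, its total level is at most $m$. Otherwise
that part stays in $\omega$, and Proposition~\ref{gadget}(b) applies.

Take a subset of a member of $y^F\theta\,U_1[\nu]$. If it does not contain
$F$, its total level is at most $g+\nu+\lev\theta\leq m$. Otherwise it lies
in some $y^F\theta'U_1[\nu']$. If $m-\lev\theta'\geq K$, it belongs to
$\Delta_0$, since $p+2h\leq K$. If not, $(\theta',\nu')$ is admissible.
Indeed, empty blocks stay empty. The left side of (\ref{adm}) grows by the
total drop in level. The right side grows by no more, because a block can
become special only when its level drops.

\step{Purity.}
All faces have at most $2m+1$ vertices. Members of $\omega P_\omega$
extend to that size by Proposition~\ref{gadget}(b). Given a member of
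$y^F\theta\,U_1[\nu]$, raise the level of a highest $D_i$ by $(q-\mu)_+$.
Raise the spare cycle to level $1$ in $(\sigma-\sigma_0)_+$ special blocks.
Then raise the level of $Z$ until $m-\lev\theta-\nu=g$. The pair is still
admissible, and extending within cells gives a face of size
$p+2(m-g)=2m+1$.

Finally, let $G\in\Delta$ lie in a removed facet $H$ of $\Delta_0$, and
let $v\in\{u,u'\}$ be the vertex of $H$ in $U_0$. If $v\notin G$, then
$G\subseteq H\setminus\{v\}\in\Delta$, and $\tr\Delta=0$ forces
$H\setminus\{v\}$ to lie in two faces of size $2m+1$. Suppose $v\in G$. If
$G$ has total level less than $m$, then $G\cup\{u,u'\}\in\Delta_0$, as
$\nu<h$, and no facet containing this set is removed. If $G$ has total
level $m$, it lies in the same cells as $H$. As $G$ was not removed, $v=u$
and the part of $G$ in $\beta(\omega)$ is outside $E_\omega$. Extend that
part to a facet of $\tX^b$ outside $E_\omega$, and the other parts within
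their cells. The resulting facet is not removed.
\end{proof}

\subsection*{Counting the facets}
We first let $m\to\infty$ with $\lambda$ fixed. Let $a_i$ be the number of
facets of $N^i(Z)$. The ratio
$$
\frac{a_{i-1}}{a_i}=\frac{i(|Z|-i)}{(|Z|-2i+2)(|Z|-2i+1)}
$$
increases with $i$, and at $i=m$ it tends to $\xi<1/4$. So
$a_{m-i}/a_m\to\xi^i$ for each $i$, with a geometric bound of ratio less
than $1/4$. Also $(1+y)^{|Z|}\equiv\sum_{i\leq m}a_ix^i \pmod{x^{m+1}}$.
Lemma~\ref{DS}(i) therefore gives
\begin{equation} \label{cyc}
\frac{f_{2m}(C_{2m+1}(n))}{2a_m}\longrightarrow
\frac{(1+\eta)^{n_0}}{1+2\eta}.
\end{equation}

Let $W^\circ$ be the product $W$ without the factor $Z$, and let $\Pi$ be
the weight of all its faces. Thus $\Pi=\prod((1+\eta)^r-\eta^r)$, the
product being over its complete towers, with $r$ their numbers of
vertices. Put $n_1=p+|U|$ and
$\sum_je_jx^j=y^p(1+y)^{|U|}/(1+2y)$. Applying Lemma~\ref{DS}(i) to each
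$Y^j$, we get
\begin{equation} \label{base}
\frac{f_{2m}(\Delta_0)}{2a_m}\longrightarrow
\Pi\sum_{j\leq J}\frac{f_{2j}(Y^j)}2\,\xi^j
=\Pi\Bigl(\frac{(1+\eta)^{n_1}-\eta^{n_1}}{1+2\eta}-\sum_{j<K}e_j\xi^j\Bigr).
\end{equation}

Choose a cell of $W^\circ$ at random, with probability proportional to its
weight. The factors are then independent. Let $N_0$ be the right side of
(\ref{adm}) for this cell. Put
$$
\Theta_\nu=\sum_{i\geq0,\ N_0\leq p+i<K-\nu}\binom{p+2i}{i}(-\xi)^i
$$
if the cell has at least $p^2/2$ empty blocks of each type, and
$\Theta_\nu=0$ otherwise. Apart from $y^FL$, every set that we added or
removed has more than $m$ vertices. By Lemma~\ref{DS} and (\ref{catalan}),
\begin{equation} \label{gain}
\frac{f_{2m}(\Delta)-f_{2m}(\Delta_0)}{2a_m}
=\frac1{a_m}[x^m]\frac{y^pL(y)}{1+2y}\longrightarrow
\Pi\,\xi^p\sum_{\nu<h}\wt U_1[\nu]\;\mathbb E\,\Theta_\nu .
\end{equation}

It suffices to prove that the limits in (\ref{base}) and (\ref{gain}) add
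up to more than the limit in (\ref{cyc}) when $\lambda$ is large. We divide
all three by $\Pi(1+\eta)^{|U|}\xi^p$ and let $\eta\to0$.

Since $r_b\geq2p$ and $z_b\leq2p^2(1+\eta)^{2r_b}$, we have
$$
\eta^{n_1}+T\eta^{2p+1}+\sum_b2z_b\eta^{r_b}=o(\xi^p).
$$
Also $(1+\eta)^p\to e^2$. So the difference between (\ref{cyc}) and the
first term of (\ref{base}) tends to $0$ after normalization.

On the circle $|x|=2\xi$, the functions $(y/x)^p$, $(1+y)^{|U|}$ and
$(1+2y)^{-1}$ are bounded uniformly in $\eta$. By Cauchy's estimate,
$\sum_{j\geq K}|e_j|\xi^j=O(2^{-p}\xi^p)$. Hence the second term of
(\ref{base}), normalized, has the same limit as $-(\eta/\xi)^p$, namely
$-e^{-2}$.

The same estimate gives $\binom{p+2i}{i}\xi^i=O(2^{-i})$, and this term
tends to $2^i/i!$ for fixed $i$. So $|\Theta_\nu|\leq e^2+o(1)$ always.
If $N_0=p+2$ and there are enough empty blocks, then
$$
\Theta_\nu\longrightarrow\sum_{i\geq2}\frac{(-2)^i}{i!}=1+e^{-2}.
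$$
These two conditions hold with probability at least $1-\delta-o(1)$, for
the following reasons. The levels on the $D_i$ tend to independent Poisson
variables of mean $4$, so $\mu=t_0$ with probability at least
$1-\delta-o(1)$. The number of empty blocks of a given type is binomial
with mean at least $p^2$. By Chebyshev's inequality it is below $p^2/2$
for some type with probability $O(1/p)$. The expected number of special
blocks is $\sum_bz_b\pi_b\tau_b=o(p^2)$, by Proposition~\ref{gadget}(d),
so $\sigma\leq\sigma_0$ with probability $1-o(1)$. Finally, $\mu=t_0$ and
$\sigma\leq\sigma_0$ give $N_0=2g+3=p+2$.

The numbers $\wt U_1[\nu]/(1+\eta)^{|U|}$ tend to the Poisson
probabilities of mean $8$. So the normalized limit in (\ref{gain}) is at
least
$$
(1-\delta)^2(1+e^{-2})-\delta e^2-o(1),
$$
which exceeds $1$ for small $\eta$. This is more than the loss $e^{-2}$,
and Theorem~\ref{main} follows. \qed

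\section{Additional remarks} \label{remarks}

\paragraph{\bf 1.}
For an Eulerian complex of dimension $2m$ we have
$f_{2m}=2(h_0+\dots+h_m)$. So the complexes of Theorem~\ref{main} also
violate Stanley's inequality $h_i\leq\binom{n-d+i-1}{i}$ for some
$i\leq m$, where $d=2m+1$.

\medskip
\paragraph{\bf 2.} {\bf Odd dimensions.}
The identity $\sum_vf_{j-1}(\lk v)=(j+1)f_j(\Delta)$, which underlies the
short simplicial $h$-vector of \cite{HN}, shows that an odd-dimensional
Eulerian complex satisfies the UBC whenever its vertex links do.
Theorem~\ref{main} shows that this argument cannot extend the theorem of
\cite{HN} to arbitrary singularities. We have not constructed an
odd-dimensional counterexample. Nor does our construction decide Kalai's
conjecture \cite[Section 7]{Novik}, whose hypothesis concerns the Betti
numbers of links.

\medskip
\paragraph{\bf 3.} {\bf The number of vertices.}
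Let $n(d)$ be the least number such that the UBC holds for all
$(d-1)$-dimensional Eulerian complexes with at least $n(d)$ vertices.
Klee's theorem gives $n(d)=O(d^2)$. Theorem~\ref{main} gives
$n(d)/d\to\infty$ for odd $d$. The order of $n(d)$ remains open, as does
the smallest dimension of a counterexample. Ours are very large.

\medskip
\paragraph{\bf 4.}
Lemma~\ref{segments} was suggested by the interval partitions of the
nonempty subsets of a set that are used to compute the Stanley depth of
the maximal ideal \cite{BHKTY}. No result of that paper is needed here.

\end{document}
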